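\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\D}{\mathrm D}
\newcommand{\pD}{{}^p\mathrm D}
\newcommand{\pH}{{}^p\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\sH}{\mathscr H}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fB}{\mathfrak B}
\newcommand{\Fl}{\mathcal F\ell}
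\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Bmu}{\mathrm{Bun}_{G,\mu^{-1}}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\BB}{\mathrm{BB}}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\im}{im}

\title{Intersection cohomology from open Igusa stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Caraiani, Hamann and Zhang obtain the intersection cohomology of a Shimura variety by applying a Hecke operator to a self-dual perverse sheaf on $\Bun_G$. They assume that the datum is of PEL type AC, that the prime is unramified, and that the boundary has codimension at least two. We prove the same statement for every Shimura variety of abelian type and every prime. The Igusa stack does not have to be compactified: the sheaf turns out to be the image, in perverse sheaves, of the map that forgets supports on the open Igusa stack. This comes from a theorem valid for all Shimura varieties, which says that direct image along the Hodge--Tate period map of the minimal compactification is perverse $t$-exact. We also prove perversity with integral coefficients.
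\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A noncompact Shimura variety has two natural self-dual cohomology theories. Interior cohomology is the image of compactly supported cohomology in ordinary cohomology, and is defined by the open variety alone. Intersection cohomology is defined on the Baily--Borel compactification, and it is the one that matches the discrete automorphic spectrum. The two differ already for the modular curve, where interior cohomology misses the classes in degrees $0$ and $2$.

Igusa stacks \cite{Zha,DvHKZ1,Kim,DvHKZ2} express the compactly supported and the ordinary cohomology through two complexes on the stack $\Bun_G$ of Fargues--Scholze \cite{FS}. Caraiani, Hamann and Zhang \cite{CHZ} found a third complex that does the same for intersection cohomology. They construct it on the minimal compactification of the Igusa stack, using moduli descriptions of compactified Igusa varieties, and this ties their result to PEL data at unramified primes.

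We show that the third complex is the image of the first in the second. In other words, interior cohomology and intersection cohomology agree when the image is formed on $\Bun_G$. This description makes sense wherever the open Igusa stack exists, and we prove it in that generality, without integral models.

\subsection{The main theorem}

Let $(\mathsf G,\mathsf X)$ be a Shimura datum of dimension $d$ with Hodge cocharacter $\mu$. Let $p\neq\ell$ be primes, let $E$ be the completion of the reflex field at a place above $p$, and put $G=\mathsf G_{\Q_p}$. Fix a sufficiently small tame level $K^p$. For $K\subset G(\Q_p)$ compact open, let $j\colon\Sh_K\hookrightarrow\Sh_K^*$ be the Shimura variety of level $K^pK$ over $E$ with its minimal compactification. Let $\cS_K\subset\cS_K^*$ be the associated diamonds, and $\cS_\infty\subset\cS^*_\infty$ their limits over $K$. Put
\[
\IC_K=j_{!*}(\Lambda[d]),\qquad \IH_\Lambda=\varinjlim_K R\Gamma(\Sh^*_{K,\overline E},\IC_K).
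\]
The coefficient ring $\Lambda$ is a finite self-injective $\Z_\ell[\sqrt p]$-algebra, a finite extension $L$ of $\Q_\ell(\sqrt p)$, or the ring of integers $\cO_L$.

Let $\pi^\circ\colon\cS_\infty\to\Fl$ be the Hodge--Tate period map. The Beauville--Laszlo map sends the flag variety $\Fl$ onto an open substack $\Bmu$ of $\Bun_G$. Its strata $i_b\colon\Bun_G^b\hookrightarrow\Bmu$ are indexed by $B(G,\mu^{-1})$. We write $\Fl^b$ for their preimages and put $d_b=\langle2\rho,\nu_b\rangle$.

\begin{assumption}\label{ass}
There are v-stacks $\overline\pi\colon\Igs=\Igs_{K^p}\to\Bmu$ with $\cS_\infty\simeq\Igs\times_{\Bmu}\Fl$ which, as $K^p$ varies, satisfy the axioms of \cite{Kim}: the isomorphism is Hecke equivariant, and the absolute Frobenius of $\Igs$ acts trivially on the fiber product. The dualizing complex of $\Igs$ is constant.
\end{assumption}

By \cite[Theorem I]{DvHKZ2}, \emph{Assumption~\ref{ass} holds for every Shimura datum of abelian type and every $p$}. Its last sentence will be used only for self-duality.

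We regard $\Igs$ and $\Bun_G$ over $\overline{\mathbb F}_p$ and put
\[
\cF_c=\overline\pi_!\Lambda,\qquad \cF=\overline\pi_*\Lambda .
\]
For $\Lambda=\cO_L$ these mean the limits of the complexes for $\cO_L/\ell^n$ in the category $\D_{\mathrm{lis}}$ of \cite{FS}, and for $\Lambda=L$ we then invert $\ell$.

\begin{theorem}\label{thm:main}
Let $(\mathsf G,\mathsf X)$ be of abelian type and $p$ any prime, or more generally suppose that Assumption~\ref{ass} holds. Then $\cF_c\in\pD^{\le0}$ and $\cF\in\pD^{\ge0}$ on $\Bmu$, and the sheaf
\begin{equation}\label{eq:def}
\cF_{\IC}:=\im\bigl(\pH^0(\cF_c)\longrightarrow\pH^0(\cF)\bigr)
\end{equation}
has the following properties.
\begin{enumerate}
\item \emph{(Self-duality)} It is Verdier self-dual if $\Lambda$ is self-injective. It is universally locally acyclic (ULA) if $\Lambda$ is regular.
\item \emph{(Perversity)} It is perverse, and it is torsion-free as a perverse sheaf if $\Lambda=\cO_L$.
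\item \emph{(Hecke operator)} There is an isomorphism
\[
i_1^*T_\mu\cF_{\IC}\simeq\IH_\Lambda(d/2),
\]
equivariant for $G(\Q_p)\times W_E$ and for the Hecke operators away from $p$.
\item \emph{(Stalks)} Let $\Lambda$ be finite and $b\in B(G,\mu^{-1})$. There is a geometric point of $\Fl^b$ whose fiber in $\cS_\infty^*$ is a cofiltered limit of affinoid rigid spaces $T_\beta$ of pure dimension $d_b$, over a field with pro-$p$ absolute Galois group, such that
\[
i_b^*\cF_{\IC}\simeq\varinjlim_\beta R\Gamma(T_\beta,\IC_{T_\beta})[-d_b]
\]
as complexes of $\Lambda$-modules.
\item \emph{(Comparison)} Under \cite[Assumption 1.1]{CHZ}, it is the sheaf constructed in \cite{CHZ}.
\end{enumerate}
\end{theorem}

\begin{remark}
In \cite[Theorem 1.2]{CHZ} the datum is of PEL type AC, the group $G$ is unramified, and the boundary has codimension at least $2$. Theorem~\ref{thm:main} needs none of these conditions; for instance $G$ may be wildly ramified or not quasi-split. Formula \eqref{eq:def} is new in the setting of \cite{CHZ} as well. So is perversity for $\Lambda=\cO_L$, where only the inclusion in $\pD^{\le0}$ is proved there.
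\end{remark}

We deduce Theorem~\ref{thm:main} from a statement about the flag variety which carries no hypothesis on the datum. It uses a perverse $t$-structure on equivariant sheaves on $\Fl$, introduced in Definition~\ref{def:t}.

\begin{theorem}\label{thm:flag}
Let $(\mathsf G,\mathsf X)$ be any Shimura datum, let $p$ be any prime, and let $\Lambda$ be finite. The map $\pi^\circ$ extends to $\pi\colon\cS^*_\infty\to\Fl$, and $\pi_*$ is perverse $t$-exact on $G(\Q_p)$-equivariant complexes that are constructible along the Baily--Borel strata in the sense of \S\ref{ss:BB}. The intersection complex $\IC$ at infinite level satisfies
\[
\pi_*\IC=\im\bigl(\pH^0(\pi^\circ_!\Lambda[d])\longrightarrow\pH^0(\pi^\circ_*\Lambda[d])\bigr).
\]
\end{theorem}

\subsection{Applications}

The other perverse cohomology sheaves of $\cF$ also have a meaning. The Hecke operator turns them into the terms of the perverse Leray spectral sequence of $j$.

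\begin{corollary}\label{cor:leray}
Under Assumption~\ref{ass}, for $\Lambda$ finite and every $n$,
\[
i_1^*T_\mu\,\pH^n(\cF)\simeq\varinjlim_KR\Gamma\bigl(\Sh^*_{K,\overline E},\pH^n(j_*\Lambda[d])\bigr)(d/2).
\]
The same holds for $\cF_c$ and $j_!$.
\end{corollary}

Wherever the Hecke operator is exact, it commutes with the image in \eqref{eq:def}. To state the consequence, extend scalars to $\Lambda=\overline\Q_\ell$, or to $\Lambda=\overline{\mathbb F}_\ell$ with $\ell\nmid|\pi_0(Z(G))|$. Let $(-)_\phi$ be localization at a semisimple $L$-parameter $\phi$, as in \cite[Appendix A]{HL}.

\begin{corollary}\label{cor:generic}
Suppose that Assumption~\ref{ass} holds, and that $i_1^*T_\mu$ is $t$-exact on $\phi$-local ULA complexes on $\Bmu$. Then $(\IH_\Lambda)_\phi$ is concentrated in degree $0$, where it equals
\[
\im\Bigl(\varinjlim_KH^d_c(\Sh_{K,\overline E},\Lambda)\longrightarrow\varinjlim_KH^d(\Sh_{K,\overline E},\Lambda)\Bigr)_\phi .
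\]
\end{corollary}

The exactness hypothesis is local; see \cite{HL} and \cite[\S7.3]{CHZ} for cases in which it is known. The concentration in one degree extends a result of \cite[\S7.3]{CHZ}.

\subsection{Proof ideas}

Caraiani and Scholze \cite{CS} observed that the Hodge--Tate period map is both proper and, in a sense, affine, so that it should preserve perversity as a finite map does. They proved this for nearby cycles on formal models of the flag variety. Versions on $\Bun_G$, based on the affineness of (partially compactified) Igusa varieties, appear in \cite{HL,DvHKZ1,CHZ}. We take one more consequence from the analogy: a $t$-exact functor preserves images, and an intermediate extension is an image.

The difficulty is that $\pi_*\IC$ is not known beforehand to come from $\Bun_G$, or even to be constant along Newton strata. We therefore define perversity on $\Fl$ point by point, in terms of the Abhyankar dimension $\delta(x)$ of the residue field. Pullback from $\Bun_G$ is exact up to shift because the maximum of $\delta$ on $\Fl^b$ is $d-d_b$.

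For the exactness of $\pi_*$ we show that the fiber over $x$ is a limit of affinoids of dimension $d-\delta(x)$, transversal to the boundary strata. To do so we approximate $\delta(x)$ coordinates of $\pi$ by functions at finite level. Artin vanishing for affinoids then gives one half of the exactness, and duality gives the other. The use of fibers over Abhyankar points in place of generic fibers follows \cite{BM,BH}. The passage between equivariant complexes and complexes at finite level follows \cite{CHZ}.

\subsection{Concluding remarks}

Outside abelian type the existence of the Igusa stack remains a hypothesis of Theorem~\ref{thm:main}, although not of Theorem~\ref{thm:flag}. Part (4) describes the stalks through affinoids. In the setting of \cite{CHZ}, part (5) and their theorem identify the stalks, with their $J_b(\Q_p)$-action, with the intersection cohomology of algebraic Igusa varieties. We do not prove this algebraic description in the other cases. Nor do we address the decomposition over automorphic representations proposed in \cite[\S7.5]{CHZ}.

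\subsection{Organization of the paper}

Section~\ref{s:prelim} sets up the $t$-structures. Section~\ref{s:HT} describes the period map and its fibers. Theorem~\ref{thm:flag} is proved in \S\ref{s:exact}, Theorem~\ref{thm:main} in \S\ref{s:FIC}, and the corollaries in \S\ref{s:app}.

\section*{Notation and conventions}

Functors are derived. Until \S\ref{ss:adic} the ring $\Lambda$ is finite and self-injective, and $\D(Y)=\D_{\text{\'et}}(Y,\Lambda)$ is the category of \cite{Sch17}. We write $C$ for the completed algebraic closure of $E$, and $\breve E$ for the completed maximal unramified extension. From now on the levels $K\subset G(\Q_p)$ are pro-$p$.

Let $\mathbb F_q$ be the residue field of $E$ and $\varphi$ the absolute $q$-Frobenius. For a diamond $Y$ over $\Spd E$ with an action of $G(\Q_p)$, put
\[
\langle Y\rangle=\bigl[\,(Y/\varphi^\Z\times_{\mathbb F_q}\overline{\mathbb F}_p)\,/\,\underline{G(\Q_p)}\,\bigr].
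\]
Each $[Y_{\breve E}/\underline K]$ is an \'etale cover of $\langle Y\rangle$. We set
\[
\fS=\langle\cS_\infty\rangle,\qquad\fS^*=\langle\cS^*_\infty\rangle,\qquad\fF=\langle\Fl\rangle,\qquad\fB=\langle\Spd E\rangle .
\]
A complex on $\fB$ is a complex of representations of $G(\Q_p)\times W_E$. The maps $a\colon\fS^*\to\fB$ and $f\colon\fF\to\fB$ are proper. On $\fS^*$ and $\fF$, the symbol $\DD$ denotes Verdier duality relative to $\fB$.

The stack $\fF$ is the part of the Hecke correspondence for $\mu$ that lies over the trivial bundle. Thus the Beauville--Laszlo map $h\colon\fF\to\Bmu$ is a cohomologically smooth surjection, and
\begin{equation}\label{eq:hecke}
i_1^*T_\mu A=f_*h^*A[d](d/2).
\end{equation}
See \cite[\S8.4]{DvHKZ1} and \cite[\S7.1]{CHZ}, whose normalization we use.

\section{Preliminaries}\label{s:prelim}

\subsection{Abhyankar dimension}

For an extension $\kappa'/\kappa$ of non-archimedean fields, let $\delta(\kappa'/\kappa)$ be the transcendence degree of the residue extension plus the rational rank of $|\kappa'^\times|/|\kappa^\times|$. This number is additive in towers. It is unchanged by tilting and by passage to completed algebraic closures. For a point $x$ of a rigid space over $\kappa$, or a geometric point above it, let $\sH(x)$ be the completed residue field with its rank one valuation, and put $\delta(x/\kappa)=\delta(\sH(x)/\kappa)$. The maximum of this function is the dimension of the space. We abbreviate $\delta(x/C)$ to $\delta(x)$.

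\begin{lemma}\label{lem:cd}
Let $A\in\D(\Fl_C)$ satisfy $A_x\in\D^{\le-2\delta(x)}$ at every geometric point $x$. Then $R\Gamma(\Fl_C,A)\in\D^{\le0}$.
\end{lemma}

\begin{proof}
We refine the usual proof of the bound on cohomological dimension by fibration in curves.

Let $X$ be the projective line over a geometric point $\Spa(C',C'^+)$. Let $\cG$ be a sheaf on $X$ whose stalks vanish wherever $\delta(x/C')=1$. We claim that $H^i(X,\cG)=0$ for $i>0$. Let $\nu$ be the projection from the \'etale site of $X$ to the topological space of the Berkovich projective line over $C'$. By continuity \cite[Proposition 14.9]{Sch17}, the stalk of $R^i\nu_*\cG$ at $x$ is $H^i(\nu^{-1}(x),\cG)$. If $\delta(x/C')=1$, this vanishes for all $i$. If $\delta(x/C')=0$, the extension $\sH(x)/C'$ is immediate. Then $\nu^{-1}(x)=\Spa(\sH(x),\sH(x)^+)$ for a valuation ring $\sH(x)^+$, and the absolute Galois group of $\sH(x)$ is pro-$p$. So the stalk vanishes for $i>0$.

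It remains to see that $R^0\nu_*\cG$ is soft. A section on a closed subset extends to a closed neighborhood whose boundary is a finite set of points of type $2$. It vanishes near those points, so it extends by zero. This proves the claim.

Since $X$ has cohomological dimension $2$, the claim gives
\begin{equation}\label{eq:line}
R\Gamma(X,B)\in\D^{\le0}\quad\text{whenever $B_x\in\D^{\le-2\delta(x/C')}$ for all $x$.}
\end{equation}
By proper base change and the additivity of $\delta$, it follows that direct image along $(\mathbb P^1_C)^n\to(\mathbb P^1_C)^{n-1}$ preserves the hypothesis of the lemma. Hence the lemma holds for $(\mathbb P^1_C)^n$, and by extension by zero it holds for $R\Gamma_c(\mathbb A^n_C,-)$. Excision along the Schubert cells finishes the proof.
\end{proof}

\subsection{A perverse $t$-structure on the flag variety}

\begin{definition}\label{def:t}
Let $\pD^{\le0}(\fF)$ consist of the complexes $A$ with $A_x\in\D^{\le-\delta(x)}$ at every geometric point $x$ of $\Fl_C$. Let $\pD^{\ge1}(\fF)$ be its right orthogonal.
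\end{definition}

The category $\pD^{\le0}(\fF)$ is closed under colimits and extensions. It is presentable, being a limit of presentable categories along left adjoints. So this is a $t$-structure by \cite[Proposition 1.4.4.11]{Lur}.

\begin{proposition}\label{prop:dual}
We have $\DD(\pD^{\le0}(\fF))\subset\pD^{\ge0}(\fF)$.
\end{proposition}

\begin{proof}
Let $A\in\pD^{\le0}$ and $B\in\pD^{\le-1}$. By Lemma~\ref{lem:cd} and proper base change along the cover $\Spd C\to\fB$, the complex $f_*(A\otimes B)$ lies in $\D^{\le-1}(\fB)$. Hence $\Hom(B,\DD A)=\Hom(f_*(A\otimes B),\Lambda)=0$.
\end{proof}

\subsection{Comparison with $\Bun_G$}

We identify $\D(\Bun_G^b)$ with the derived category of smooth representations of $J_b(\Q_p)$. A complex $A$ on $\Bmu$ lies in $\pD^{\le0}$ if $i_b^*A\in\D^{\le d_b}$ for all $b$, and in $\pD^{\ge0}$ if $i_b^!A\in\D^{\ge d_b}$ for all $b$. The dualizing complex of $\Bun_G$ is constant, so here $\DD=R\mathcal Hom(-,\Lambda)$; see \cite[\S7.1]{CHZ}.

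Call a complex of $\Lambda$-modules \emph{finite} if the sum of its cohomology groups is finite. Call $A\in\D(\Bmu)$ \emph{admissible} if $(i_b^*A)^{K_b}$ is finite for all $b$ and all open pro-$p$ subgroups $K_b\subset J_b(\Q_p)$.

\begin{lemma}\label{lem:adm}
A complex $A$ is admissible if and only if $\RHom(B,A)$ is finite for every compact $B$. Admissible complexes are stable under perverse truncation, and $\DD$ is an involution on them which exchanges $\pD^{\le0}$ and $\pD^{\ge0}$. If $\Lambda$ is regular, they are ULA.
\end{lemma}

\begin{proof}
By \cite[\S V.4]{FS}, the functors $A\mapsto(i_b^*A)^{K_b}$ are corepresented by a family of compact generators, and $i_{b!}$ and $i_b^*$ preserve compact objects. This gives the first assertion, and shows that $i_b^!$ and $i_{b*}$ preserve admissibility. So do $i_b^*$, $i_{b!}$ and the standard truncations on a stratum. Perverse truncations are built from these operations and cones.

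By \cite[\S V.6]{FS}, duality exchanges $i_b^*$ and $i_b^!$, and a complex is reflexive if all the $(i_b^*A)^{K_b}$ are. On $\Bun_G^b$, duality is the smooth dual up to a twist and the shift $[-2d_b]$. The assertion on $\DD$ follows because $\Lambda$ is self-injective. The last assertion is \cite[Theorem V.7.1]{FS}.
\end{proof}

The next lemma is a form of the dimension formula for Newton strata in \cite[\S4.2]{CS}, and is proved with the same torsor.

\begin{lemma}\label{lem:newton}
For $b\in B(G,\mu^{-1})$, the maximum of $\delta$ on $\Fl^b_C$ is $d-d_b$, and $\Fl^b(C)\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $\mathcal M\to\Fl^b_C$ be the local Shimura variety at infinite level. It is a torsor under the automorphism group $\mathcal J_b$ of the bundle $\mathcal E_b$. It is also a pro-finite \'etale cover of a nonempty smooth rigid space of dimension $d$ \cite[Lectures 23, 24]{SW}. So it has $C$-points, and the maximum of $\delta$ on it is $d$.

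By \cite[Proposition III.5.1]{FS}, the v-sheaf $\mathcal J_b$ is the product of $\underline{J_b(\Q_p)}$ and the Banach--Colmez space of the positive slope part of $\operatorname{ad}\mathcal E_b$. This part has degree $d_b$. Its slopes are at most $1$, since $\mu$ is minuscule and $b\in B(G,\mu^{-1})$. By \cite[Proposition II.2.5]{FS}, every geometric fiber of $\mathcal M\to\Fl^b_C$ is therefore the product of $\underline{J_b(\Q_p)}$ and a perfectoid open polydisc of dimension $d_b$.

Take the fiber over the completed algebraic closure of $\sH(x)$. Its map to $\mathcal M$ is quasi-pro-\'etale, so it preserves completed algebraic closures of residue fields. Hence the maximum of $\delta$ on the points of $\mathcal M$ above $x$ is $\delta(x)+d_b$. Now take the maximum over $x$.
\end{proof}

\begin{proposition}\label{prop:h}
The functor $h^*[d]$ is conservative and perverse $t$-exact on admissible complexes.
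\end{proposition}

\begin{proof}
It is conservative because $h$ is surjective, and right $t$-exact by Lemma~\ref{lem:newton}. Let $A\in\pD^{\ge0}$ be admissible. By Lemma~\ref{lem:adm} we have $A=\DD A'$ with $A'\in\pD^{\le0}$. As $h$ is cohomologically smooth, $h^*$ commutes with $R\mathcal Hom(-,\Lambda)$. Since $f^!\Lambda=\Lambda(d)[2d]$, we get $h^*A[d]=\DD(h^*A'[d](d))$. Proposition~\ref{prop:dual} applies.
\end{proof}

We call an open subset $U\subset\Fl_C$ \emph{basic} if $U=\{|s_i|\le|s_0|\text{ for all }i\}$, where $s_0,\dots,s_N$ are sections without common zero of a positive power of the anticanonical bundle. Basic open subsets are affinoid and form a basis of the topology. Each is stable under all sufficiently small $K$.

\begin{lemma}\label{lem:gen}
For $U$ basic and stable under $K$, the functor $A\mapsto R\Gamma([U/\underline K],h^*A)$ on $\D(\Bmu)$ is corepresented by a compact object $B_{U,K}$. These objects generate, even if for each $U$ one keeps only the sufficiently small $K$.
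\end{lemma}

\begin{proof}
Base change to $\Spd C$ does not change $\D(\Bmu)$ \cite[Corollary V.2.3]{FS}. The map $[U/\underline K]\to\Bmu\times\Spd C$ is cohomologically smooth, so pullback along it has a left adjoint. Let $B_{U,K}$ be the value of this adjoint on $\Lambda$. It is compact because $U$ is qcqs of finite cohomological dimension and $K$ is pro-$p$.

Let $A$ be right orthogonal to these objects. Taking the colimit over $K$ gives $R\Gamma(U,h^*A)=0$. Taking the colimit over the neighborhoods $U$ of a $C$-point shows that $h^*A$ vanishes there. Every $\Fl^b$ has a $C$-point, so $A=0$.
\end{proof}

\section{The period map on the minimal compactification}\label{s:HT}

In this section and the next, the Shimura datum and the prime are arbitrary. Propositions~\ref{prop:extend} and~\ref{prop:affinoid} go back to Scholze \cite{Sch15}. See \cite{BP,HJ} for data of abelian and pre-abelian type, and \cite{Nat} for the extension of the period map for general data and large $p$. We give uniform proofs, which do not use perfectoidness.

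\subsection{Extension to the boundary}

\begin{lemma}\label{lem:approx}
Let $X=\varprojlim X_\alpha$ be a cofiltered limit, in diamonds, of qcqs rigid spaces over a complete extension of $\Q_p$. Let $g\in\cO(X)$ and $n\ge0$. Then for some $\alpha$ there are a finite affinoid cover $(W_r)$ of $X_\alpha$ and functions $g_r\in\cO(W_r)$ with $|g-g_r|\le|p^n|$ above $W_r$.
\end{lemma}

\begin{proof}
Let $y\in|X|$. By the Ax--Sen--Tate theorem, the value of $g$ at $y$ lies in the completed union of the residue fields of the images of $y$. So some function $g_y$, defined near the image of $y$ in some $X_\alpha$, satisfies $|g-g_y|\le|p^n|$ at $y$, and hence on a quasi-compact open neighborhood of $y$. Finitely many such neighborhoods cover $X$, and they descend to a cover of some $X_\alpha$.
\end{proof}

Choose a smooth projective toroidal compactification at one level, and normalize it in the deeper levels. This gives a tower $\cS_K^\tor$ with limit $\cS_\infty^\tor$. By the work of Diao--Lan--Liu--Zhu \cite{DLLZ}, the map $\pi^\circ$ extends to $\pi^\tor\colon\cS^\tor_{\infty,C}\to\Fl_C$, and the tangent bundle of $\Fl_C$ pulls back to $\Omega^1(\log)$; see \cite[\S4.4]{BP} and \cite[Theorem 1.1.4]{RC}. A power of $\Omega^d(\log)$ descends to an ample line bundle $\mathcal L$ on the minimal compactification \cite[Proposition 3.4]{Mum}. Thus there is a very ample power $\cO(1)$ of the anticanonical bundle of $\Fl$ such that $\pi^{\tor*}\cO(1)$ is the pullback of such an $\mathcal L$.

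\begin{proposition}\label{prop:extend}
The map $\pi^\circ$ extends uniquely to a Hecke equivariant map $\pi\colon\cS_\infty^*\to\Fl$ over $\Spd E$. Over $C$ we have $\pi^*\cO(1)\simeq\mathcal L$.
\end{proposition}

\begin{proof}
Let $Z=\varprojlim Z_K$ be the fiber of $\cS^\tor_{\infty,C}\to\cS^*_{\infty,C}$ over a geometric point $\Spa(C',\cO_{C'})$. The varieties $Z_K$ are proper, and they are connected because $\Sh_K^*$ is normal.

We claim that $\cO(Z)=C'$. Let $g\in\cO^+(Z)$ vanish at a chosen $C'$-point. By Lemma~\ref{lem:approx}, the class of $g$ modulo $p$ comes from some $H^0(Z_K,\cO^+/p)$. This module is almost isomorphic to $\cO_{C'}/p$ \cite[Theorem 3.17]{Sch13}. Hence $g\in p^{1/2}\cO^+(Z)$, and iterating gives $g=0$.

The restriction of $\pi^{\tor*}\cO(1)$ to $Z$ is trivial, so the claim shows that $\pi^\tor$ is constant on $Z$. The same holds for the pullback of any section of $\cO(1)$, viewed as a map to the total space of $\mathcal L$. The targets are separated, so these maps descend along the v-cover $\cS^\tor_{\infty,C}\to\cS^*_{\infty,C}$. This gives $\pi$ over $C$ and the isomorphism of line bundles.

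The equalizer of two maps to $\Fl$ is closed, and $\cS_\infty$ is dense in $\cS_\infty^*$. Uniqueness follows. So do equivariance and descent to $E$, since they hold for $\pi^\circ$.
\end{proof}

\subsection{Affinoid neighborhoods}

\begin{proposition}\label{prop:affinoid}
Let $U\subset\Fl_C$ be basic. For all sufficiently small $K$, the open subset $\pi^{-1}(U)$ is the preimage of an affinoid open subset $V_{U,K}\subset\cS^*_{K,C}$.
\end{proposition}

\begin{proof}
Raising the sections to a power, write $U=\{|s_i|\le|s_0|\}$ with $s_i\in H^0(\Fl_C,\cO(m))$. As in \cite{Sch15}, we use the $s_i$ to build a model. By Lemma~\ref{lem:approx} there are a level $K$, a finite affinoid cover $(W_r)$ of $\cS^*_{K,C}$, and sections $s_{i,r}\in\mathcal L^m(W_r)$ with
\[
|s_i-s_{i,r}|\le|p|\max_n|s_n|\qquad\text{above }W_r.
\]
We may take these data to be defined over a finite extension $E'/E$. After refining the cover, one of the $s_{i,r}$ dominates the others on $W_r$; call it $e_r$.

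By Raynaud's theory, there is a normal flat projective $\cO_{E'}$-model $\mathscr X$ of $\Sh^*_{K,E'}$ for which each $W_r$ comes from an open subset of the special fiber $\mathscr X_0$. The ratios $e_r/e_{r'}$ have absolute value one. By normality and formal GAGA, they define a line bundle $\mathscr L$ on $\mathscr X$ with generic fiber $\mathcal L^m$. Modulo $p$, the $s_{i,r}$ glue to sections $\bar s_i$ that generate $\mathscr L/p$.

Witaszek's theorem \cite[Theorem 1.2]{Wit} says that a line bundle on a proper $\cO_{E'}$-scheme is semiample if it is semiample on both fibers. So there is a proper map $g\colon\mathscr X\to\mathscr X'$ with $R^0g_*\cO=\cO$ such that a power of $\mathscr L$ is the pullback of an ample bundle. It is an isomorphism on generic fibers, because $\mathcal L$ is ample.

Let $\mathscr X_0\to Z\to\mathbb P^N$ be the Stein factorization of the map given by the $\bar s_i$. The scheme $Z$ depends only on the powers of $\mathscr L|_{\mathscr X_0}$, so it is also the Stein factorization of $\mathscr X_0\to\mathscr X_0'$. As $g$ has geometrically connected fibers, $Z\to\mathscr X_0'$ is a finite universal homeomorphism. The locus $\bar s_0\ne0$ in $Z$ is affine, hence so is its image in $\mathscr X'_0$. The generic fiber of the corresponding affine open formal subscheme of $\mathscr X'$ is the required affinoid. At smaller levels take its preimage, which is finite over it.
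\end{proof}

\subsection{The fibers}

Let $x$ be a rank one point of $\Fl_C$, and let $C_x$ be the completed algebraic closure of $\sH(x)$. Let $Y_x$ be the fiber of $\pi$ over $\Spa(C_x,\cO_{C_x})$.

\begin{proposition}\label{prop:fiber}
There are a complete field $\kappa\supset C$ with pro-$p$ absolute Galois group and a cofiltered presentation
\[
Y_x=\varprojlim_\beta T_\beta
\]
by affinoid rigid spaces over $\kappa$, with the following properties.
\begin{enumerate}
\item The map $Y_x\to\cS^*_{\infty,C}$ is the limit of maps $T_\beta\to\cS^*_{K_\beta,C}$, with the $K_\beta$ cofinal.
\item Let $Z\to\Sh^*_{K_\beta,C}$ be a map from a smooth variety of pure dimension $n$. Then the pullback of $Z$ to $T_\beta$ is empty, or smooth over $\kappa$ of pure dimension $n-\delta(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $e=\delta(x)$. For invertible functions $u$ and $v$, write $u\equiv v$ if $u/v\in1+p^2\cO^+$.

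\emph{Step 1: coordinates at finite level.} By the definition of $\delta$, there are invertible functions $t_1,\dots,t_e$ on a basic neighborhood $U$ of $x$ such that
\begin{equation}\label{eq:monomial}
\Bigl|\sum_Ic_It^I\Bigr|_x=\max_I|c_I|\,|t^I|_x
\end{equation}
for all Laurent polynomials over $C$. Fix $i$. By Lemma~\ref{lem:approx}, for small $K$ there are a finite affinoid cover $(W_r)$ of $V_{U,K}$ and functions $g_r\in\cO(W_r)^\times$ with $g_r\equiv t_i$ above $W_r$. The space $V_{U,K}$ is affinoid, so by Tate's acyclicity theorem $\log(g_r/g_{r'})=c_r-c_{r'}$ with $c_r\in\cO(W_r)$. For large $k$, the functions $g_r^{p^k}\exp(-p^kc_r)$ glue to an element $t_i'\in\cO(V_{U,K})^\times$ with $t_i'\equiv t_i^{p^k}$. Replacing $t_i$ by $t_i^{p^k}$ preserves \eqref{eq:monomial}. So we may assume $t_i'\equiv t_i$ for all $i$.

\emph{Step 2: the base field.} Let $\eta=t(x)\in\mathbb G_m^e$, a monomial point, and put $\kappa_0=\sH(\eta)$. By \eqref{eq:monomial}, every nonzero Laurent polynomial $P$ satisfies $P(t')\equiv P(t)$ on $Y_x$. So both $t$ and $t'$ map $Y_x$ to $\Spa(\kappa_0,\cO_{\kappa_0})$. They define homomorphisms
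\[
\sigma,\sigma'\colon\kappa_0\to\cO(Y_x),\qquad\sigma'(c)\equiv\sigma(c)\ \text{ for }c\ne0 .
\]
The map $\sigma$ factors through $C_x$, so it extends to the maximal tamely ramified extension $\kappa_0^t$ of $\kappa_0$.

We extend $\sigma'$ to $\kappa_0^t$, keeping the congruence. By Zorn's lemma, it is enough to pass from an intermediate field $\kappa_1$ to $\kappa_1(\theta)$ in two cases. In the first, $\theta$ is a root of a monic integral polynomial with irreducible separable reduction. In the second, $\theta^n\in\kappa_1$ for a prime $n\ne p$, and $|\theta|\notin|\kappa_1^\times|$. In either case, Hensel's lemma in the $p$-adically complete ring $\cO^+(Y_x)$ gives a root $\theta'\equiv\sigma(\theta)$ of the polynomial transported by $\sigma'$. The powers of $\theta$ give an orthogonal basis of $\kappa_1(\theta)$ over $\kappa_1$, so the congruence persists.

Let $\kappa$ be the completion of $\kappa_0^t$. Its absolute Galois group is pro-$p$.

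\emph{Step 3: the presentation.} The point $\Spa(\sH(x),\cO_{\sH(x)})$ is the limit of its basic neighborhoods, so its fiber is the limit of the affinoids $V_{U,K}$. The diamond $Y_x$ is pro-finite \'etale over this fiber, and finite \'etale covers descend through such limits \cite[Proposition 11.23]{Sch17}. Hence $Y_x=\varprojlim V_\alpha$, where each $V_\alpha$ is an affinoid that is \'etale over some $\cS^*_{K,C}$ and on which $t'$ is defined.

By Step 2, we may replace $V_\alpha$ in this limit by the fiber $V_{\alpha,\eta}$ of $t'$ over $\eta$, which is affinoid over $\kappa_0$. The extension of $\sigma'$ is a section of the pro-finite \'etale map
\[
\varprojlim_\alpha V_{\alpha,\eta}\widehat\otimes_{\kappa_0}\kappa\longrightarrow Y_x .
\]
Its image is an intersection of open and closed subsets, each of which descends to some stage. Let the $T_\beta$ be the open and closed subsets of the spaces $V_{\alpha,\eta}\widehat\otimes_{\kappa_0}\kappa$ that contain the image of the section. This gives the presentation and (1).

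\emph{Step 4: transversality.} The pullback $Z'$ of $Z$ to $V_\alpha$ is smooth over $C$ of pure dimension $n$. Let $z$ be a classical point of the fiber $Z'_\eta$, so that $\sH(z)$ is finite over $\kappa_0$. The logarithmic partial derivatives on $\mathbb G_m^e$ define continuous derivations of $\kappa_0$. They extend to $\sH(z)$, since the characteristic is zero. Evaluating on them shows that $dt'_1,\dots,dt'_e$ are linearly independent in $\Omega^1_{Z'/C}\otimes\sH(z)$. So $t'\colon Z'\to\mathbb G_m^e$ is smooth at $z$. As this holds at every classical point, $Z'_\eta$ is empty or smooth of pure dimension $n-e$.
\end{proof}

As $\Sh^*_{K_\beta}$ is projective, the map in (1) comes from a map of schemes $\Spec\cO(T_\beta)\to\Sh^*_{K_\beta,C}$.

\begin{corollary}\label{cor:artin}
If $P$ is a bounded constructible complex in $\pD^{\le0}(\Sh^*_{K,C})$, then $R\Gamma(Y_x,P)\in\D^{\le-\delta(x)}$.
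\end{corollary}

\begin{proof}
We use Artin vanishing for affinoids. Let $R$ be an affinoid algebra over an algebraically closed field, and let $\cG$ be a torsion sheaf on $\Spec R$ supported on a closed subset of dimension at most $m$. Then the cohomology of $\cG$ on $\Spa R$ vanishes in degrees above $m$; see \cite{Han}, \cite[\S7]{BM} and \cite[Theorems 3.1, 4.4]{GZ}. For sheaves of $\Lambda$-modules the same holds over $\kappa$, since the Galois group of $\kappa$ is pro-$p$.

The sheaf $\mathcal H^{-n}(P)$ has support of dimension at most $n$, and so does its pullback to any deeper level. Divide the support into smooth pieces and apply Proposition~\ref{prop:fiber}(2). On $T_\beta$ the support then has dimension at most $n-\delta(x)$. Thus $R\Gamma(T_\beta,P)\in\D^{\le-\delta(x)}$, and we pass to the colimit over $\beta$.
\end{proof}

\section{Perverse $t$-exactness of the period map}\label{s:exact}

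\subsection{Passage to finite level}

Let $q_K\colon[\cS^*_{\infty,\breve E}/\underline K]\to\cS^*_{K,\breve E}$ be the natural map. For $A\in\D^+(\fS^*)$, restrict $A$ to the source of $q_K$ and put $A_K=q_{K*}A$. By the $n$-th stratum of $\Sh_K^*$ we mean the union of the Baily--Borel strata of dimension $n$. These strata are smooth and compatible with Hecke translation and change of level \cite[\S3.7]{Pin}. So they define strata $i_n\colon\fS_n\hookrightarrow\fS^*$.

\begin{lemma}\label{lem:levels}\leavevmode
\begin{enumerate}
\item The functors $A\mapsto A_K$ are exact for the standard $t$-structures. On $\cS^*_{\infty,\breve E}$, the complex $A$ is the colimit of the pullbacks of the $A_K$. In particular these functors are jointly conservative.
\item They commute with $i^*$, $i_*$, $i_!$ and $i^!$, for $i$ the inclusion of a locally closed union of strata.
\item For bounded $A$ there is an isomorphism $(\DD A)_K\simeq\DD(A_K)$, where the second dual is relative to $\breve E$. It is compatible with the biduality maps.
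\end{enumerate}
\end{lemma}

\begin{proof}
The group $K$ acts transitively on the geometric fibers of $\cS_\infty^*\to\cS_K^*$. Let $y$ be a geometric point of $\cS^*_{\infty,\breve E}$, with stabilizer $K_y$ in $K$. By qcqs base change \cite[Proposition 17.6]{Sch17}, the stalk of $A_K$ below $y$ is the complex of $K_y$-invariants of $A_y$. The group $K_y$ is pro-$p$ and acts smoothly, which gives (1).

In (2), the cases of $i^*$ and $i_!$ follow from base change. The case of $i_*$ holds because $[\cS^*_{\infty,\breve E}/\underline K]\to\fS^*$ is \'etale. The case of $i^!$ follows from the excision triangle.

For (3), let $a_K$ be the structure map of $\cS^*_{K,\breve E}$, and let $r\colon[\Spd\breve E/\underline K]\to\Spd\breve E$ be the projection. Then $a_{K*}q_{K*}=r_*a_*$, so the trace of $a$ induces a map $q_{K*}a^!\Lambda\to a_K^!\Lambda$. Composing with evaluation gives a pairing $(\DD A)_K\otimes A_K\to a_K^!\Lambda$, and hence a map $(\DD A)_K\to\DD(A_K)$. Invariants and coinvariants of $K$ agree, so $r_*$ is also left adjoint to $r^*$. Let $B$ be the free sheaf of $\Lambda$-modules on an \'etale open of $\cS^*_{K,\breve E}$. Then our map induces the identification
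\begin{align*}
\RHom(B,q_{K*}\DD A)&=\RHom(a_*(q_K^*B\otimes A),\Lambda)=\RHom(r_*a_*(q_K^*B\otimes A),\Lambda)\\
&=\RHom(a_{K*}(B\otimes A_K),\Lambda)=\RHom(B,\DD(A_K)).
\end{align*}
So it is an isomorphism. The two biduality maps are adjoint to the same pairing, and therefore agree.
\end{proof}

\subsection{The intersection complex at infinite level}\label{ss:BB}

The space $\Sh_K^*(\mathbb C)$ is topologically locally trivial along its strata; see for instance \cite{GHM}. Hence the bounded constructible complexes on $\Sh^*_{K,\breve E}$ whose cohomology is lisse on the strata are stable under duality, under the four functors of Lemma~\ref{lem:levels}(2), and under perverse truncation. Analytification is fully faithful on constructible complexes and commutes with these operations; see \cite[\S27]{Sch17} and \cite[\S2.2]{CHZ}.

Let $\D_{\BB}(\fS^*)$ be the category of bounded complexes $A$ such that every $A_K$ is the analytification of such a complex. It contains $j_!\Lambda$ and $j_*\Lambda$. By Lemma~\ref{lem:levels}, it is stable under $\DD$ and its objects are reflexive.

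Glue a $t$-structure on $\D^+(\fS^*)$ by the conditions $i_n^*A\in\D^{\le-n}$ and $i_n^!A\in\D^{\ge-n}$, as in \cite[\S1.4]{BBD}. By Lemma~\ref{lem:levels}, the functors $A\mapsto A_K$ are $t$-exact for it, so it restricts to $\D_{\BB}(\fS^*)$. We have $j_!\Lambda[d]\in\pD^{\le0}$ and $j_*\Lambda[d]\in\pD^{\ge0}$. Define
\begin{equation}\label{eq:IC}
\IC=\im\bigl(\pH^0(j_!\Lambda[d])\to\pH^0(j_*\Lambda[d])\bigr)\in\D_{\BB}(\fS^*).
\end{equation}
Its image at level $K$ is the analytification of $\IC_K$. Lemma~\ref{lem:levels}(1) and the comparison theorem for proper varieties give
\begin{equation}\label{eq:IH}
a_*\IC\simeq\IH_\Lambda .
\end{equation}

The action of $W_E$ in \eqref{eq:IH} is the restriction of the Galois action. Indeed, the same construction can be made on $[\cS^*_\infty/\underline{G(\Q_p)}]$ over $\Spd E$, where it computes the Galois action. Absolute Frobenius acts canonically trivially on \'etale sheaves, compatibly with pullback and direct image, and descending in this way gives \eqref{eq:IC}. This is the argument of \cite[Theorem 8.4.10]{DvHKZ1}. The same remarks apply to $j_!\Lambda$, to $j_*\Lambda$, and to their perverse cohomology sheaves.

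\subsection{Proof of Theorem~\ref{thm:flag}}

Proposition~\ref{prop:extend} gives a map $\pi\colon\fS^*\to\fF$ over $\fB$. It is proper, since both stacks are proper over $\fB$.

Let $A\in\D_{\BB}(\fS^*)$ lie in $\pD^{\le0}$. At a rank one point $x$ of $\Fl_C$, proper base change, Lemma~\ref{lem:levels}(1) and Corollary~\ref{cor:artin} give
\[
(\pi_*A)_x=\varinjlim_KR\Gamma(Y_x,A_K)\in\D^{\le-\delta(x)} .
\]
Now consider a geometric point $\Spa(C_x,C_x^+)$ of higher rank, and let $u$ be the inclusion of $Y_x$ in the fiber over it. The complex $A$ is overconvergent, being a colimit of complexes pulled back from schemes. A check on stalks then shows that $A\to u_*u^*A$ is an isomorphism on this fiber. So the stalk of $\pi_*A$ is the same as at the rank one point. We conclude that $\pi_*A\in\pD^{\le0}(\fF)$.

If instead $A\in\pD^{\ge0}$, then $\DD A\in\pD^{\le0}$ by Lemma~\ref{lem:levels}(3). Since $\pi$ is proper and $A$ is reflexive, $\pi_*A=\DD(\pi_*\DD A)$. This lies in $\pD^{\ge0}(\fF)$ by the previous paragraph and Proposition~\ref{prop:dual}.

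Thus $\pi_*$ is $t$-exact, so it commutes with $\pH^0$ and with images. Apply it to \eqref{eq:IC}, using $\pi_*j_!=\pi^\circ_!$ and $\pi_*j_*=\pi_*^\circ$. \qed

\section{The sheaf $\cF_{\IC}$ and its stalks}\label{s:FIC}

We now impose Assumption~\ref{ass} and prove Theorem~\ref{thm:main}.

\subsection{Finite coefficients}

The axioms of an Igusa stack give $\fS=\Igs\times_{\Bmu}\fF$. The map $\pi^\circ$ is partially proper, representable in locally spatial diamonds and of finite dimension. These properties descend to $\overline\pi$, since $h$ has sections pro-\'etale locally. Base change for $\overline\pi_!$ and smooth base change for $\overline\pi_*$ \cite[Propositions 22.19, 23.16]{Sch17} give
\begin{equation}\label{eq:bc}
h^*(\cF_c\to\cF)\simeq\pi_*(j_!\Lambda\to j_*\Lambda).
\end{equation}

\begin{lemma}\label{lem:finite}
Let $A\in\D(\Bmu)$. If $h^*A\simeq\pi_*P$ for some $P\in\D_{\BB}(\fS^*)$, then $A$ is admissible.
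\end{lemma}

\begin{proof}
For $U$ basic and $K$ small we have
\begin{equation}\label{eq:BUK}
\RHom(B_{U,K},A)=R\Gamma([\pi^{-1}(U)/\underline K],P)=R\Gamma(V_{U,K},P_K).
\end{equation}
An affinoid over $C$ has finite cohomology with coefficients in an algebraic constructible complex \cite[Theorem 1.1.1]{Ber}. By Lemma~\ref{lem:gen}, every compact object lies in the thick subcategory generated by the $B_{U,K}$. So Lemma~\ref{lem:adm} applies.
\end{proof}

In particular $\cF_c$ and $\cF$ are admissible, and so are their perverse cohomology sheaves and $\cF_{\IC}$. The functors $h^*[d]$ and $\pi_*$ are $t$-exact by Proposition~\ref{prop:h} and Theorem~\ref{thm:flag}. So \eqref{eq:bc} yields
\begin{equation}\label{eq:pH}
h^*\,\pH^n(\cF_c)[d]\simeq\pi_*\,\pH^n(j_!\Lambda[d]),\qquad
h^*\,\pH^n(\cF)[d]\simeq\pi_*\,\pH^n(j_*\Lambda[d]).
\end{equation}
Since $h^*$ is conservative, it follows that $\cF_c\in\pD^{\le0}$ and $\cF\in\pD^{\ge0}$. Taking images for $n=0$ gives
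\begin{equation}\label{eq:key}
h^*\cF_{\IC}[d]\simeq\pi_*\IC .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(1), (2), (3) and (5) for finite $\Lambda$]
Perversity holds by construction, and the ULA property follows from Lemma~\ref{lem:adm}.

A trivialization of the dualizing complex of $\Igs$ identifies $\cF$ with $\DD\cF_c$. The map $\cF_c\to\cF$ is then adjoint to the symmetric pairing $\cF_c\otimes\cF_c\to\cF_c\to\Lambda$ given by product and trace. As $\cF_c$ is reflexive, this map is its own dual. By Lemma~\ref{lem:adm}, its image $\cF_{\IC}$ is self-dual. This proves (1).

The isomorphism in (3) is the combination of \eqref{eq:hecke}, \eqref{eq:key} and \eqref{eq:IH}. A Hecke correspondence away from $p$ is finite \'etale on $\fS$ and on $\Igs$, and finite on $\fS^*$. Through pullback and trace it acts on both sides of \eqref{eq:bc}, compatibly. An endomorphism of a morphism determines the induced endomorphism of the image. So \eqref{eq:key} is Hecke equivariant.

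For (5), let $\Igs\subset\Igs^*$ be the minimal compactification used in \cite{CHZ}; the open part is our $\Igs$ by the uniqueness theorem of \cite{Kim}. Let $\cF'$ be the direct image of their intersection complex on $\Igs^*$. It comes with a factorization $\cF_c\to\cF'\to\cF$. Their complex is given by Deligne's formula for a stratification that pulls back to the Baily--Borel stratification of $\fS^*=\Igs^*\times_{\Bmu}\fF$ \cite[Theorem 1.15]{CHZ}. By smooth and proper base change, $h^*[d]$ therefore carries this factorization to
\[
\pi_*\bigl(j_!\Lambda[d]\to\IC\to j_*\Lambda[d]\bigr).
\]
By Lemma~\ref{lem:finite}, $\cF'$ is admissible. Proposition~\ref{prop:h} and Theorem~\ref{thm:flag} now show that it is perverse, a quotient of $\pH^0(\cF_c)$, and a subobject of $\pH^0(\cF)$. Hence $\cF'=\cF_{\IC}$.
\end{proof}

\subsection{Stalks}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(4)]
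By Lemma~\ref{lem:newton}, there is a rank one point $x\in\Fl^b_C$ with $\delta(x)=d-d_b$. Let the $T_\beta$ be as in Proposition~\ref{prop:fiber}. By \eqref{eq:key} and Lemma~\ref{lem:levels}(1),
\[
i_b^*\cF_{\IC}\simeq R\Gamma(Y_x,\IC)[-d]\simeq\varinjlim_\beta R\Gamma(T_\beta,\IC_{K_\beta})[-d].
\]
It remains to show that $\IC_{K_\beta}[d_b-d]$ pulls back to the intersection complex of $T_\beta$, in the sense of \cite[\S4]{BH}. We may do this on $\Spec\cO(T_\beta)$.

Factor the inclusion of a stratum $Z$ as $Z\hookrightarrow\overline Z\to\Sh^*_{K_\beta,C}$, where $\overline Z$ is smooth and proper and $\overline Z\setminus Z$ is a strict normal crossings divisor. Apply Proposition~\ref{prop:fiber}(2) to $\overline Z$ and to all intersections of its boundary components. It shows that the pullback of $\overline Z$ to $T_\beta$ is regular, with a strict normal crossings boundary. Taking the open stratum for $Z$, we see that $T_\beta$ has pure dimension $d_b$ and that the preimage of the open stratum is dense in it.

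By Abhyankar's lemma, the direct image of a lisse sheaf along $Z\hookrightarrow\overline Z$ commutes with pullback to $T_\beta$. By proper base change, so does its direct image to $\Sh^*_{K_\beta,C}$. By d\'evissage, the functors $i_n^!$ commute with pullback to $T_\beta$ on complexes that are lisse along the strata. The $n$-th stratum pulls back to a smooth space of dimension $n-(d-d_b)$. So the pullback of $\IC_{K_\beta}[d_b-d]$ satisfies the strict support and cosupport conditions that characterize the intersection complex.
\end{proof}

\subsection{$\ell$-adic coefficients}\label{ss:adic}

Put $\cO=\cO_L$ and $\Lambda_n=\cO/\ell^n$, and indicate coefficients by a subscript. In $\D_{\mathrm{lis}}(\Bmu,\cO)$, the functors $A\mapsto(i_b^*A)^{K_b}$ and $A\mapsto(i_b^!A)^{K_b}$ are corepresented by compact objects \cite[\S VII.7]{FS}. So they commute with limits and with inverting $\ell$. Since $(\Lambda_m\otimes_\cO\Lambda_n)_m$ is pro-isomorphic to $\Lambda_n$, the reductions modulo $\ell^n$ of $\cF_{c,\cO}$ and $\cF_\cO$ are $\cF_{c,\Lambda_n}$ and $\cF_{\Lambda_n}$.

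We also use a result of Gabber, recorded in \cite[Appendix A]{CHZ}: the natural map
\begin{equation}\label{eq:gabber}
(\IC_{K,\cO}/\ell^n)_n\longrightarrow(\IC_{K,\Lambda_n})_n
\end{equation}
is a pro-isomorphism. Indeed, it is shown there that $\IC_{K,\Lambda_n}$ is the image of the reduction modulo $\ell^n$ of an injection of torsion-free perverse sheaves, with source $\IC_{K,\cO}$ and torsion cokernel $Q$. So \eqref{eq:gabber} is surjective, and its kernels $Q[\ell^n]$ form a pro-zero system under multiplication by $\ell$.

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\Lambda=\cO$ and $\Lambda=L$]
Put $\cG=\varprojlim_n\cF_{\IC,\Lambda_n}$. The cone of $\cF_{\IC,\Lambda_n}\to\cF_{\Lambda_n}$ lies in $\pD^{\ge0}$, and the cone of $\cF_{c,\Lambda_n}\to\cF_{\IC,\Lambda_n}$ lies in $\pD^{\le-1}$. Lower perverse bounds pass to limits. Upper bounds pass to limits of admissible complexes, by the Mittag-Leffler property of finite groups. Hence $\cF_{c,\cO}\in\pD^{\le0}$ and $\cF_\cO\in\pD^{\ge0}$. Moreover $\cG$ is perverse, a quotient of $\pH^0(\cF_{c,\cO})$, and a subobject of $\pH^0(\cF_\cO)$. Therefore
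\[
\cF_{\IC,\cO}=\varprojlim_n\cF_{\IC,\Lambda_n}.
\]
Since $\cF_\cO/\ell=\cF_{\Lambda_1}$ lies in $\pD^{\ge0}$, multiplication by $\ell$ is injective on $\pH^0(\cF_\cO)$. This proves (2).

The functor $i_1^*T_\mu$ commutes with limits \cite[\S IX.2]{FS}. The map $\IH_\cO\to\varprojlim_n\IH_{\Lambda_n}$, with the limit taken in smooth representations, is an isomorphism on $K$-invariants by \eqref{eq:gabber}. This proves (3).

For the ULA property, we must show that $\RHom(B,\cG)$ is perfect for every compact $B$ \cite[Proposition VII.7.9]{FS}. This complex is derived $\ell$-complete, so it is enough that $\RHom_\cO(B/\ell,\cG)$ be finite. The object $B/\ell$ is compact over $\Lambda_1$. By Lemma~\ref{lem:gen}, we may replace it by some $B_{U,K}$ with coefficients in $\Lambda_1$. Then \eqref{eq:BUK} and \eqref{eq:gabber} give
\begin{align*}
\RHom_\cO(B_{U,K},\cG)&=\varprojlim_n\RHom_\cO\bigl(\Lambda_1,R\Gamma(V_{U,K},\IC_{K,\Lambda_n})\bigr)[-d]\\
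&=R\Gamma(V_{U,K},\IC_{K,\cO}/\ell)[-d-1],
\end{align*}
which is finite. The same argument shows that $\cF_{c,\cO}$ and $\cF_\cO$ are ULA. Part (5) follows from the case of finite coefficients, because the integral sheaf of \cite{CHZ} is also defined as the limit of the torsion ones.

Inverting $\ell$ is $t$-exact and commutes with $i_1^*T_\mu$, which gives everything for $\Lambda=L$ except self-duality. The trivializations of the dualizing complex of $\Igs$ over the rings $\Lambda_n$ form an inverse system of nonempty finite sets, so they can be chosen compatibly. Then
\[
\DD\cF_{c,\cO}=\varprojlim_n\DD\cF_{c,\Lambda_n}=\cF_\cO .
\]
On ULA objects, duality commutes with inverting $\ell$ \cite[\S7.1]{CHZ}. By \cite[\S VII.7]{FS}, Lemma~\ref{lem:adm} holds for ULA objects over the field $L$. So the proof of self-duality for finite $\Lambda$ applies.
\end{proof}

\section{Applications}\label{s:app}

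\begin{proof}[Proof of Corollary~\ref{cor:leray}]
Apply $f_*$ to \eqref{eq:pH}. The left side is computed by \eqref{eq:hecke}, and the right side as in \eqref{eq:IH}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
A ULA complex on $\Bmu$ is functorially the direct sum of its localizations \cite[Proposition A.5]{HL}. So $(-)_\phi$ is $t$-exact on such complexes, and it commutes with Hecke operators. By hypothesis, the functor
\[
\Phi(A)=(i_1^*T_\mu A)_\phi(-d/2)
\]
is then $t$-exact. Applying it to \eqref{eq:def} shows that $\Phi(\cF_{\IC})$ is the image of $H^0\Phi(\cF_c)\to H^0\Phi(\cF)$, placed in degree $0$. By Theorem~\ref{thm:main}(3), we have $\Phi(\cF_{\IC})=(\IH_\Lambda)_\phi$. By \eqref{eq:hecke} and \eqref{eq:bc}, and by passage to the limit in the $\ell$-adic case, the map $\Phi(\cF_c)\to\Phi(\cF)$ is the localization of
\[
\varinjlim_KR\Gamma_c(\Sh_{K,\overline E},\Lambda)[d]\longrightarrow\varinjlim_KR\Gamma(\Sh_{K,\overline E},\Lambda)[d].\qedhere
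\]
\end{proof}

\end{document}
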